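\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\pa}{\partial}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title{Generic Plateau laws for strongly competing systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the segregated states of any number of strongly competing species, that is, energy minimizing maps into a tree with one vertex. In dimension three we prove that the free boundary of a generic state obeys Plateau's laws. It consists of smooth interfaces, of curves along which three interfaces meet at $120^\circ$, and of isolated points modelled on the regular tetrahedron. In particular, at most four species meet at any point. The proof rests on a transversality theorem valid in every dimension $n$: generically, a unique blow-up has index at most $n$, and so involves at most $n+1$ species.
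\end{abstract}

\section{Introduction}

Let $N\ge2$ and $\Sigma_N:=\{te_j: t\ge0,\ j=1,\dots,N\}\subset\R^N$. Given a bounded, connected, smooth open set $\Omega\subset\R^n$, let $\cU_N(\Omega)$ be the set of maps $U=(u_1,\dots,u_N)\in H^1(\Omega;\Sigma_N)$ which minimize $\int_\Omega|\nabla U|^2$ among the maps with the same trace. It is closed in $H^1$, hence a complete metric space. The sets $\omega_j:=\{u_j>0\}$ are open and disjoint. The nodal set and the multiplicity of a point are
\[
\cN_U:=\{x\in\Omega:U(x)=0\},\qquad m_U(x):=\#\{j:x\in\overline{\omega_j}\}.
\]

At a nodal point, the normalized rescalings of $U$ converge along subsequences to homogeneous minimizers, which we call \emph{cones}. The simplest cones are the following, extended trivially in the remaining variables.
\begin{itemize}
\item $\mathbf P$ has two components, $x_1^+$ and $x_1^-$.
\item $\mathbf Y$ has three components, the restrictions of $r^{3/2}|\cos(3\theta/2)|$ to its three nodal sectors in $\R^2$.
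\item $\mathbf T$ has four congruent components. Each is positive, homogeneous and harmonic in the cone over a face of a regular tetrahedron centered at $0\in\R^3$, and vanishes elsewhere.
\end{itemize}
A nodal point is a \emph{Plateau point} if its blow-up is unique and equals $\mathbf P$, $\mathbf Y$ or $\mathbf T$, up to a rotation, a positive factor and a relabeling.

There are many other cones. Every homogeneous harmonic polynomial gives one, and any number of species can meet at a point. Lanzara, Montefusco, Nesi and Spadaro \cite{LMNS} proved that in the plane only $\mathbf P$ and $\mathbf Y$ occur generically, and they expected similar behaviour in other settings. Our main result gives the complete generic picture in space.

\begin{theorem}\label{t:main}
Let $\Omega\subset\R^3$ and $N\ge2$. For every compact $K\subset\Omega$, the maps $U$ such that every point of $\cN_U\cap K$ is a Plateau point form an open dense subset of $\cU_N(\Omega)$. Hence, for $U$ in a residual subset of $\cU_N(\Omega)$:
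\begin{itemize}
\item[i.] at most four species meet at any point, and the $4$-points are isolated;
\item[ii.] $\cN_U$ consists of analytic surfaces, of $C^{1,\alpha}$ curves along which three of them meet at $120^\circ$, and of the $4$-points, near each of which it is a $C^{1,\alpha}$ image of the cone over the edges of a regular tetrahedron.
\end{itemize}
\end{theorem}

The list cannot be shortened, since each of the three models persists under small perturbations.

The main step holds in every dimension. The \emph{index} of a cone is the number of independent homogeneous solutions of the linearized equation whose degree is smaller than that of the cone (see \S\ref{ss:jacobi}). Let $\cN_U^*$ be the set of nodal points at which the blow-up is unique.

\begin{theorem}\label{t:index}
Let $\Omega\subset\R^n$, $n\ge2$, and $N\ge2$. For $U$ in a residual subset of $\cU_N(\Omega)$ and every $I\geq1$, the set of points of $\cN_U^*$ whose blow-up has index at least $I$ has Hausdorff dimension at most $n-I$, and is empty if $I>n$. In particular:
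\begin{itemize}
\item[i.] $m_U\le n+1$ on $\cN_U^*$, and $\dim\{x\in\cN_U^*:m_U(x)\ge k\}\le n+1-k$ for $2\le k\le n+1$;
\item[ii.] if $n\ge4$, the points of $\cN^*_U$ which are not Plateau points form a set of dimension at most $n-4$.
\end{itemize}
\end{theorem}

For $n=2$ blow-ups are always unique, and we recover the theorem of \cite{LMNS}, with the number of species kept fixed. For $n=3$ we prove that $\cN_U^*=\cN_U$ for every $U\not\equiv0$. For $n\ge4$ we do not know whether this holds, and Theorem \ref{t:index} says nothing about points with more than one blow-up.

\subsection{The competition model}
Consider nonnegative solutions of
\[
\Delta u_j=\beta\, u_j\sum_{k\ne j}u_k\quad\text{in }\Omega,\qquad j=1,\dots,N,
\]
with fixed $\Sigma_N$-valued boundary data. As $\beta\to+\infty$ they converge to the element of $\cU_N(\Omega)$ with those data \cite{CTV2,WZ}. Theorem \ref{t:main} thus describes how the species generically divide a three-dimensional habitat. The perturbation used in the proof is mild: once the data are Lipschitz, we only change the values of one species, on an arbitrarily small piece of $\pa\Omega$.

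\subsection{Geometry of the free boundary}
The nodal set is smooth outside a set of codimension two \cite{GS,CL,TT}, which is rectifiable \cite{Al}. The lowest singular frequency is $3/2$ \cite{ST}. Ognibene and Velichkov \cite{OV} proved regularity near $\mathbf Y$, and De Silva, Savin and Shahgholian \cite{DSS} recently proved regularity near $\mathbf T$. These theorems describe $\cN_U$ where one of the models occurs. They do not say that other cones can be avoided. For soap films the other cones are excluded by minimality \cite{Ta}; here they are minimizing, and only genericity can remove them.

The proof in \cite{LMNS} uses the Hopf differential, which is holomorphic only in the plane. We count Jacobi fields instead. The difference of two solutions with the same kind of singularity must decay almost as fast as the solutions do. At a cone of index $I$ this imposes $I$ conditions, while the singular point has only $n$ coordinates. Arguments of this kind are known for isolated singularities of minimal submanifolds \cite{LW,CLW}. Here the singularities need not be isolated. As in \cite{DSS}, we control the linearization through the subharmonicity of the distance between two solutions.

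Two more steps are needed when $n=3$. The first is uniqueness of blow-ups at arbitrary singular points. We follow the scheme of Simon \cite{Si}, with a gradient inequality obtained from Kurdyka's theorem \cite{Ku}. The second is that $\mathbf P$, $\mathbf Y$, $\mathbf T$ are the only cones of index at most three. This is related to the tetrahedral conjecture of \cite{HHT}. It concerns the Laplacian with $\mathbb Z/2$ holonomy studied in \cite{HH,TW,CH}, and our proof uses conformal transplantation \cite{He} and polarization \cite{BS}.

\subsection{Structure of the paper}
Section \ref{s:2} introduces Jacobi fields and the index. In Section \ref{s:3} we remove the points of high index. Sections \ref{s:4} and \ref{s:5} contain the two steps specific to dimension three. The theorems are proved in Section \ref{s:6}.

\section{Segregated states and Jacobi fields}\label{s:2}

A \emph{state} in a connected open set $D$ is a local minimizer $U:D\to\Sigma_N$ of the Dirichlet energy. We write
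\[
\hat u_j:=u_j-\sum_{k\ne j}u_k,\qquad d(U,V):=\sum_j|u_j-v_j|.
\]

\subsection{Known results}
We use the following facts; see \cite{GS,CTV1,CL,TT,WZ} and the survey \cite{OVs}.

(A) A map $U\in H^1_{\rm loc}(D;\Sigma_N)$ is a state if and only if every $u_j$ is subharmonic and every $\hat u_j$ is superharmonic. Each trace on $\pa\Omega$ is attained by exactly one state in $H^1(\Omega;\Sigma_N)$. States satisfy $\|\nabla U\|_{L^\infty(B_{1/2})}\le C\|U\|_{L^2(B_1)}$, and bounded families of states are precompact, locally uniformly and in $H^1_{\rm loc}$. If $U,V$ are states, then $d(U,V)$ is subharmonic; indeed, it equals $u_j-\hat v_j$ where $u_j>v_j$.

(B) Let $U\not\equiv0$, and let $H(x,r)>0$ be the mean of $|U|^2$ on $\pa B_r(x)$. The frequency $\cF(x,r):=\frac r2\pa_r\log H(x,r)$ is nondecreasing in $r$. It is constant on an interval $[r_1,r_2]$ only if $U$ is homogeneous about $x$ in $B_{r_2}(x)$. Its limit $\gamma_U(x)$ as $r\to0$ is upper semicontinuous in $(U,x)$. Blow-ups are the limits of
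\[
U_{x,r}:=U(x+r\,\cdot)/\sqrt{H(x,r)},
\]
and are homogeneous of degree $\gamma_U(x)$. Cones are normalized by $H(0,1)=1$.

(C) On $\cN_U$, either $\gamma_U=1$ or $\gamma_U\ge3/2$ \cite{ST}. Near a point of frequency $1$ exactly two components are present, and their difference is harmonic with nonzero gradient. The closed set $\cC_U:=\{\gamma_U\ge3/2\}$ has $\sigma$-finite $\mathcal H^{n-2}$ measure \cite{Al}. So it has zero $H^1$-capacity and does not disconnect open sets. There is $\delta_n>0$ such that every point with $3/2\le\gamma_U<3/2+\delta_n$ has the unique blow-up $\mathbf Y$. Near such a point $\cN_U$ consists of three hypersurfaces meeting at $120^\circ$ along a $C^{1,\alpha}$ manifold \cite{OV}.

(D) If $n=3$ and $U$ is uniformly close enough to $\mathbf T$ in $B_1$, then $U\circ\Xi=\mathbf T$ in $B_{1/2}$. Here $\Xi$ is $C^{1,\alpha}$-close to the identity and $D\Xi(0)$ is a multiple of an orthogonal matrix \cite[Theorem 1.1]{DSS}.

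\subsection{No species disappears in a limit}
The proof of the next lemma adapts the Harnack chains of Lin and Lin \cite{LL}.

\begin{lemma}\label{l:hidden}
Let states $U^j$ converge locally uniformly to $U\not\equiv0$. If $u_i\equiv0$ near $x$, then $u_i^j\equiv0$ in a fixed neighborhood of $x$ for large $j$. In particular, $m_U(x)$ is the number of nonzero components of any blow-up at $x$.
\end{lemma}

\begin{proof}
Choose a small ball $B_r(x)$ in which $\eta_j:=\sup u_i^j\to0$. The frequencies of the $U^j$ at points of $B_r(x)$ and at scales below $4r$ are bounded by some $\Lambda$, so uniform doubling estimates hold. Let $y\in B_r(x)$ with $u_i^j(y)>0$, and let $\rho:=\dist(y,\cN_{U^j})$. Harnack's inequality and doubling give $u^j_i(y)\ge c\min\{\rho,r\}^\Lambda$, so $\rho$ is small. They also give $\sup_{B_{4\rho}(y)}|U^j|\le Cu_i^j(y)$.

Now $u_i^j$ vanishes at a point of $\pa B_\rho(y)$. By the Lipschitz estimate, it is at most $u_i^j(y)/2$ on a fixed fraction of this sphere. The mean value property yields $y'$ with
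\[
u_i^j(y')\ge(1+c)\,u_i^j(y),\qquad |y'-y|\le Cu_i^j(y)^{1/\Lambda}.
\]
Iterate, starting from a point of $B_{r/2}(x)$. As long as the chain remains in $B_r(x)$, its length is at most $C\eta_j^{1/\Lambda}$. So for large $j$ it never leaves $B_r(x)$, while the values of $u_i^j$ along it tend to infinity. Hence no starting point exists.
\end{proof}

\subsection{Jacobi fields and index}\label{ss:jacobi}
Away from $\cC_U$, the function $|U|$ is locally the modulus of a harmonic function, determined up to sign. These functions form a harmonic section $h=h_U$ of a flat real line bundle $L_U$ over $D\setminus\cC_U$. Since $\cC_U$ has zero capacity, an $H^1$ section $f$ has $|f|\in H^1(D)$, and it can be approximated in $H^1$ by sections vanishing near $\cC_U$.

A \emph{Jacobi field} of $U$ is a harmonic section $w$ of $L_U$ which is locally bounded in $D$. Equivalently, $w$ is harmonic and has locally finite energy in $D$. Then $|w|$ is subharmonic in $D$, and Caccioppoli's inequality holds. The derivatives $\pa_eh$ and $x\cdot\nabla h$ are Jacobi fields.

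Suppose that $U^j\to U\not\equiv0$. By Lemma \ref{l:hidden}, in a small ball away from $\cC_U$ the maps $U^j$ and $U$ involve at most two common components $i,l$. The harmonic functions $u_i^j-u_l^j$ trivialize the bundles there, so sections of $L_{U^j}$ and of $L_U$ can be compared.

\begin{lemma}\label{l:lin}
Let states $U^j,V^j$ converge locally uniformly to $U\not\equiv0$, and let $d(U^j,V^j)/\eps_j$ be bounded in $L^2_{\rm loc}(D)$. Along a subsequence, $(h_{V^j}-h_{U^j})/\eps_j$ converges locally uniformly in $D\setminus\cC_U$ to a Jacobi field $w$ of $U$, and $d(U^j,V^j)/\eps_j\to|w|$ in $L^2_{\rm loc}(D)$. The same compactness holds for locally bounded sequences of Jacobi fields of the $U^j$.
\end{lemma}

\begin{proof}
In the balls just described, $h_{V^j}-h_{U^j}$ is harmonic and its modulus is $d(U^j,V^j)$. By subharmonicity, $d(U^j,V^j)/\eps_j$ is locally bounded in all of $D$. Apply the compactness of harmonic functions and dominated convergence.
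\end{proof}

Let $\bC$ be a cone of degree $\gamma$. The $H^1$ sections of $L_\bC$ over $S^{n-1}$ embed compactly in $L^2$, by Rellich's theorem away from $\cC_\bC$ and Sobolev's inequality for $|f|$. So the Laplacian has an orthonormal basis of eigensections $f_j$, with eigenvalues $\mu_j(\mu_j+n-2)$, where $0\le\mu_1\le\mu_2\le\dots$. Every Jacobi field of $\bC$ in a ball centered at $0$ has an expansion $\sum c_jr^{\mu_j}f_j$. We define
\[
\ind\bC:=\#\{j:\mu_j<\gamma\}.
\]
Since $h$ is an eigensection, $\mu_{\ind\bC+1}=\gamma$. The regular part of the sphere is connected, so eigensections have the unique continuation property and Courant's theorem holds with its usual proof. Thus a ground state has a single nodal domain, and
\begin{equation}\label{e:courant}
\#\{\text{nodal domains of }\bC\}\le\ind\bC+1.
\end{equation}

\section{Removing points of high index}\label{s:3}

Fix a cone $\bC$ of degree $\gamma$ and index $I$. Given $\delta>0$, a compact $K\subset\Omega$ and $r_0<\frac12\dist(K,\pa\Omega)$, let $Z$ be the set of pairs $(U,x)$ such that $U\in\cU_N(\Omega)\setminus\{0\}$, $x\in K$ and
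\[
\|U_{x,r}-\bC\|_{L^\infty(B_2)}\le\delta\qquad\text{for all }r\le r_0.
\]
This set is closed in $(\cU_N(\Omega)\setminus\{0\})\times K$. Put $Z_U:=\{x:(U,x)\in Z\}$.

\begin{proposition}\label{p:sard}
There is $\delta=\delta(\bC)>0$ such that, for all $K$ and $r_0$, the following holds for $U$ in a residual subset of $\cU_N(\Omega)$: the set $Z_U$ is empty if $I>n$, and has dimension at most $n-I$ if $I\le n$.
\end{proposition}

Fix $\beta\in(\mu_I,\gamma)$ and set
\[
[f]_r:=r^{-\beta}\Big(\frac1{|B_r|}\int_{B_r}f^2\Big)^{1/2}.
\]
We first show that differences of elements of $Z$ decay in this norm. Then we construct $I$ perturbations of the boundary data which violate that decay.

\subsection{Decay of differences}

\begin{lemma}\label{l:decay}
If $\delta$ is small and $(U,x),(V,y)\in Z$, then $d:=d(U(x+\cdot),V(y+\cdot))$ satisfies $[d]_{r/2}\le[d]_r$ for all $r\le r_0$.
\end{lemma}

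\begin{proof}
We claim that, if $\delta$ is small and two states each have a positive multiple within $\delta$ of $\bC$ in $B_2$, then their distance $d$ satisfies
\begin{equation}\label{e:three}
[d]_{1/2}>[d]_1\quad\Longrightarrow\quad[d]_{1/4}>[d]_{1/2}.
\end{equation}
Otherwise, after multiplying by a common factor and exchanging the two states if necessary, we find counterexamples $U^j\to\bC$ and $V^j\to c\,\bC$ with $0\le c\le1$. If $c<1$, then $d\to(1-c)|\bC|$. This contradicts $[d]_{1/2}>[d]_1$, because $\gamma>\beta$. If $c=1$, apply Lemma \ref{l:lin} with $\eps_j=[d]_{1/2}$. We obtain a Jacobi field of $\bC$ with $[w]_{1/2}=1$, $[w]_1\le1$ and $[w]_{1/4}\le1$. This is impossible, since $[w]_r^2=\sum \tilde c_j^{\,2}r^{2(\mu_j-\beta)}$ is strictly convex in $\log r$.

If the lemma failed at some $r$, then \eqref{e:three} would make $[d]_{2^{-k}r}$ increase with $k$. On the other hand, for small $\delta$ the definition of $Z$ gives $H(x,\rho/2)\le2^{-\beta-\gamma}H(x,\rho)$ for all $\rho\le r_0$, and likewise for $V$. Hence $[d]_\rho\to0$, a contradiction.
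\end{proof}

\subsection{Jacobi fields generated from the boundary}
Let $D$ be bounded, connected and smooth, and let $U$ be a state which is continuous in $\overline D$. Let $\Gamma\subset\pa D$ be nonempty and relatively open, with $u_1>0$ on $\overline\Gamma$. Near $\Gamma$, sections of $L_U$ are ordinary functions. Denote by $P$ the harmonic extension to $D$.

\begin{lemma}\label{l:runge}
For $\varphi\in C_c^\infty(\Gamma)$ there is a unique Jacobi field $w_{U,\varphi}$ with boundary values $\varphi$ on $\Gamma$ and $0$ elsewhere. Moreover:
\begin{itemize}
\item[i.] if $U^j\to U$ uniformly in $\overline D$, then $w_{U^j,\varphi}\to w_{U,\varphi}$ as in Lemma \ref{l:lin};
\item[ii.] if $B'\Subset B\Subset D$ are balls, every Jacobi field of $U$ in $B$ is a limit in $L^2(B')$ of fields $w_{U,\varphi}$.
\end{itemize}
\end{lemma}

\begin{proof}
Extend $\varphi$ to a smooth $\tilde\varphi$ supported near $\Gamma$, and minimize the Dirichlet integral in $\tilde\varphi+H^1_0(D;L_U)$. The minimizer is a Jacobi field, and $|w_{U,\varphi}|\le P|\varphi|$ by subharmonicity. The modulus of the difference of two solutions is subharmonic and vanishes on $\pa D$, which gives uniqueness. Statement i. follows from this bound, Lemma \ref{l:lin} and uniqueness.

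For ii., let $f$ be an $L^2$ section supported in $\overline{B'}$ and orthogonal to all the $w_{U,\varphi}$. Solve $-\Delta G=f$ in $H^1_0(D;L_U)$. Then
\[
0=\int fw_{U,\varphi}=-\int_\Gamma\varphi\,\pa_\nu G\qquad\text{for all }\varphi,
\]
so the Cauchy data of $G$ vanish on $\Gamma$. By unique continuation, $G=0$ in the connected set $D\setminus(\overline{B'}\cup\cC_U)$. For every Jacobi field $w$ in $B$ we get $\int fw=\int\nabla G\cdot\nabla w=0$. The Hahn--Banach theorem concludes the proof.
\end{proof}

\begin{lemma}\label{l:slow}
If $\delta$ is small and $\|U-\bC\|_{L^\infty(B_2)}\le\delta$, then $U$ has an $I$-dimensional space of Jacobi fields in $B_1$ whose nonzero elements satisfy $[w]_{1/4}>[w]_{1/2}$.
\end{lemma}

\begin{proof}
For $U=\bC$, take the span of $r^{\mu_j}f_j$, $j\le I$. The strict inequality is stable under small perturbations of a basis in $L^2(B_{1/2})$. Apply Lemma \ref{l:runge} with $D=B_1$, where $\Gamma$ lies in a phase of $\bC$. By ii., we may replace the basis by fields $w_{\bC,\varphi_j}$. By i., we may then replace these by $w_{U,\varphi_j}$.
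\end{proof}

\subsection{Proof of Proposition \ref{p:sard}}
Let $\delta$ be as in Lemmas \ref{l:decay} and \ref{l:slow}. Since $Z$ is closed and $K$ is compact, the conditions $Z_U=\emptyset$ and $\mathcal H^s_\infty(Z_U)<1/k$ are open in $U\ne0$. So it suffices to show that the conclusion holds on a dense set.

\medskip\noindent\textbf{Step 1: Lipschitz data.}
The map $\pi(X)_j:=(X_j-\sum_{k\ne j}X_k^+)^+$ retracts $\R^N$ onto $\Sigma_N$. It acts continuously on $H^1$, being built from sums and positive parts. Let smooth maps $V^j$ tend to $U\in\cU_N(\Omega)$ in $H^1$, and let $U^j$ be the state with the trace of $\pi(V^j)$. By minimality and uniqueness, $U^j\to U$ in $H^1$. It is therefore enough to approximate a state $U^0$ with Lipschitz trace $g\not\equiv0$. Such a state is continuous in $\overline\Omega$, because $P\hat g_j\le u^0_j\le Pg_j$.

After relabeling, choose $\Gamma$ with $g_1>0$ on $\overline\Gamma$. For small $\varphi\in C_c^\infty(\Gamma)$, let $U^\varphi$ be the state with trace $g+\varphi e_1$. By (A),
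\begin{equation}\label{e:lip}
d(U^\varphi,U^{\varphi'})\le P|\varphi-\varphi'|.
\end{equation}
As above, $U^\varphi\to U^0$ in $H^1$ when $\varphi\to0$ in a finite-dimensional space.

\medskip\noindent\textbf{Step 2: choice of the perturbations.}
We may assume $Z_{U^0}\ne\emptyset$. Let $x\in Z_{U^0}$. Lemma \ref{l:slow} at scale $r_0$ and Lemma \ref{l:runge}.ii. give an $I$-dimensional space $F_x\subset C^\infty_c(\Gamma)$ such that
\begin{equation}\label{e:slow}
[w_{U,\tau}(y+\cdot)]_{r_0/4}>[w_{U,\tau}(y+\cdot)]_{r_0/2}\qquad\text{for all }\tau\in F_x\setminus\{0\}
\end{equation}
when $(U,y)=(U^0,x)$. By Lemma \ref{l:runge}.i., this persists when $y$ is near $x$ and $U$ is uniformly near $U^0$. Cover $Z_{U^0}$ by finitely many such neighborhoods, and let $F\cong\R^m$ be the span of the corresponding spaces $F_x$. Set
\[
A:=\{(y,\varphi)\in K\times F:\ |\varphi|<\eta,\ (U^\varphi,y)\in Z\}.
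\]
Since $Z$ is closed, for small $\eta$ and every $(y,\varphi)\in A$, inequality \eqref{e:slow} holds at $(U^\varphi,y)$ for one of the chosen spaces $F_x$.

\medskip\noindent\textbf{Step 3: a cone condition.}
With this notation, we claim that no vector $(0,\tau)$ with $\tau\in F_x\setminus\{0\}$ is tangent to $A$ at $(y,\varphi)$. Suppose instead that $(y_j,\varphi_j)\in A$, $\eps_j\to0$ and
\[
(y_j-y,\varphi_j-\varphi)/\eps_j\to(0,\tau).
\]
By \eqref{e:lip} and Lemma \ref{l:lin}, a subsequence of $(h_{U^{\varphi_j}}-h_{U^\varphi})/\eps_j$ converges to a Jacobi field bounded by $P|\tau|$. Near $\Gamma$ these quotients are ordinary harmonic functions, so the limit equals $\tau$ on $\Gamma$. Hence it is $w_{U^\varphi,\tau}$. The states are uniformly locally Lipschitz and $|y_j-y|=o(\eps_j)$, so
\[
\eps_j^{-1}d\big(U^{\varphi_j}(y_j+\cdot),U^\varphi(y+\cdot)\big)\to|w_{U^\varphi,\tau}(y+\cdot)|\quad\text{in }L^2(B_{r_0}).
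\]
Lemma \ref{l:decay} with $r=r_0/2$ now contradicts \eqref{e:slow}.

\medskip\noindent\textbf{Step 4: conclusion.}
Near each of its points, $A$ avoids an open cone around one of finitely many $I$-dimensional planes. Splitting $A$ according to the plane, the aperture and the radius, we cover it by countably many Lipschitz graphs of dimension $n+m-I$ \cite[Lemma 15.13]{Ma}. If $I>n$, the projection of $A$ on $F$ has measure zero. If $I\le n$, Eilenberg's inequality \cite[Theorem 7.7]{Ma} gives $\dim Z_{U^\varphi}\le n-I$ for almost every small $\varphi\in F$. \qed

\section{Uniqueness of blow-ups in dimension three}\label{s:4}

\begin{proposition}\label{p:unique}
A nonzero state in a domain of $\R^3$ has a unique blow-up at every nodal point.
\end{proposition}

For a set $q\subset S^2$ with an even number of points, let $L_q$ be the flat real line bundle on $S^2\setminus q$ with holonomy $-1$ around each of them. Fix $\lambda>0$ and set
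\[
Q(f):=\int_{S^2}|\nabla f|^2-\lambda f^2.
\]
Norms without subscript are those of $L^2(S^2)$. The main point is the following inequality, which is uniform as the points of $q$ approach each other.

\begin{lemma}\label{l:KL}
Given $\lambda$ and $M$, there are $\eps_0>0$ and a continuous, increasing, concave function $\Psi$ on $[0,\infty)$, of class $C^1$ on $(0,\infty)$ and with $\Psi(0)=0$, with the following property. Let $\eps<\eps_0$, and let $q$ consist of at most $M$ points at mutual distance at least $\eps^3$. Let $\psi$ be a smooth section of $L_q$ vanishing near $q$, with
\[
\|\psi\|\le2,\qquad\|(\Delta+\lambda)\psi\|\le\eps,\qquad Q(\psi)>0.
\]
Then $\eps\,\Psi'(Q(\psi))\ge1$.
\end{lemma}

\subsection{A definable reduced energy}
``Definable'' refers to the o-minimal structure $\R_{\rm an,exp}$ \cite{DM}, generated by the exponential and by the functions analytic on closed boxes.

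\begin{lemma}\label{l:def}
Let $M$ be even. The space of $M$-tuples $q$ of distinct points of $S^2$ is covered by finitely many open semialgebraic sets $O$ with the following property. There are $\Theta>0$ and disks $D_1,\dots,D_J$, at a fixed positive distance from the points of every $q\in O$, on which $L_q$ is trivialized continuously in $q$, such that, with $\Pi f:=(\int_{D_j}f)_j\in\R^J$:
\begin{itemize}
\item[i.] $Q(f)+\Theta|\Pi f|^2\ge\frac12\|f\|_{H^1}^2$ for all $H^1$ sections $f$ of $L_q$;
\item[ii.] $\Phi(a,q):=\min_f\{Q(f)+\Theta|\Pi f-a|^2\}$ is analytic and definable on $\R^J\times O$.
\end{itemize}
\end{lemma}

\begin{proof}
Compactify the space of tuples by taking the closure of its image under
\[
q\mapsto\Big(q,\Big(\frac{q_i-q_j}{|q_i-q_j|+|q_k-q_l|}\Big)_{i\ne j,\,k\ne l}\Big).
\]
It suffices to treat a small ball $O$ around a point $q^*$ of this closure. As $q\to q^*$, the points $q_i$, the directions of their differences and the ratios of their distances all have limits, the ratios in $[0,\infty]$.

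\medskip\noindent\textbf{Step 1: coercivity.}
Divide $S^2$ into cells of small diameter $\varrho$ with uniformly Lipschitz shapes. In each cell choose a disk $D_j$, of radius comparable to $\varrho$, whose closure avoids the limits of the $q_i$. Poincar\'e's inequality, applied to $|f|$ in the cells and to $f$ in the disks, gives
\[
\|f\|^2\le C\varrho^2\|\nabla f\|^2+C\varrho^{-2}|\Pi f|^2.
\]
This proves i. Analyticity of $\Phi$ follows by pulling back with a local analytic family of diffeomorphisms moving the points. It remains to prove definability.

\medskip\noindent\textbf{Step 2: bodies.}
Call \emph{cluster} a set $\alpha$ of at least two of the points whose diameter, as $q\to q^*$, tends to zero and is infinitesimal relative to the distance from the other points. Two clusters are nested or disjoint. In each cluster choose two points whose distance $\rho_\alpha$ is comparable to the diameter. Let $z_\alpha$ be a stereographic coordinate centered at the first of them, depending analytically on it. Let $\rho_\alpha^+:=\rho_{\alpha'}$, where $\alpha'$ is the smallest cluster strictly containing $\alpha$, and $\rho_\alpha^+:=1$ if there is none. For a large fixed $R$ and small $O$, the \emph{necks}
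\[
\{R\rho_\alpha\le|z_\alpha|\le\rho_\alpha^+/R\}
\]
are disjoint and avoid $q$ and the disks $D_j$. Their complement consists of \emph{bodies}: an outer one, and one for each cluster.

In the coordinate $z_\alpha/\rho_\alpha$, the body of $\alpha$ is a disk of radius $R$ with some holes and some branch points, whose limit positions are distinct. Its conformal factor and its holes depend analytically on the points $q_i$, on $\rho_\alpha$ and on the rescaled positions, up to $\rho_\alpha=0$. So each body is the image of a fixed body, with fixed branch points, under a diffeomorphism depending analytically on these parameters. We choose the diffeomorphisms to respect the angular variables at the ends of the necks and to fix the disks $D_j$. The contribution of the bodies to $Q$ then becomes an analytic family of forms on a fixed Hilbert space $\mathcal H$, the sum of the $H^1$ spaces of the fixed bodies. These forms are coercive modulo compact terms.

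\medskip\noindent\textbf{Step 3: necks.}
Write a neck as $z_\alpha=\sqrt\kappa\,e^{t+i\theta}$ with $\log\sigma\le t\le0$. Here $\kappa\le R^{-2}$, and $\sigma\to0$ as $q\to q^*$. We minimize $Q$ on the neck with given boundary values, which is possible by i. The problem separates into Fourier modes $e^{\pm i\ell\theta}$, where $\ell\ge0$ runs over the integers or over the half-integers. The equation of a mode is
\[
f''=(\ell^2-V(y))f,\qquad y=\kappa e^{2t},\qquad V(y)=4\lambda y/(1+y)^2.
\]
For $\ell>0$ the method of Frobenius gives the solutions
\[
f_+=e^{\ell t}p^+_\ell(y),\qquad f_-=e^{-\ell t}p^-_\ell(y)+c_\ell\kappa^\ell\, t\,f_+,
\]
where $p^\pm_\ell(0)=1$, and $c_\ell=0$ unless $\ell$ is an integer. The recurrences for the coefficients have the divisors $4j(j\pm\ell)$, $j\geq1$, and the nonzero ones are at least $2$ in modulus. The resonant equation $j=\ell$ determines $c_\ell$, with divisor $2\ell$. For $j>\ell$ the logarithmic term contributes $c_\ell$ times a coefficient of $p_\ell^+$, with a factor of modulus $(2j-\ell)/(2j(j-\ell))\le1$. Hence, in the norm of absolutely convergent series on a small disk $|y|\le y_0$,
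\[
\|p_\ell^\pm-1\|+|c_\ell|y_0^\ell\le Cy_0\qquad\text{uniformly in }\ell.
\]

Regard $\kappa$, $\sigma^{1/2}$ and $\sigma\log\sigma$ as independent variables in a small polydisk; we take $R$ large so that $\kappa$ lies in it. The values of $f_+$ and $\sigma^\ell f_-$ at the two ends form a matrix which is holomorphic in these variables and close to the identity, uniformly in $\ell$. The derivatives at the ends are holomorphic and bounded by $C\ell$. So the minimal energy of the nonzero modes is a holomorphic family of bounded forms on the $H^{1/2}$ traces. It is nonnegative by i.

The mode $\ell=0$ has a basis of solutions $p(y)$ and $tp(y)+\tilde p(y)$, with $p,\tilde p$ analytic. It contributes a quadratic form in the two boundary means, with definable coefficients.

\medskip\noindent\textbf{Step 4: conclusion.}
We have reduced $Q$ to a form $\mathcal B(\xi(q))+\mathcal B_0(q)$ on $\mathcal H$. Here $\xi(q)$ is a finite list of definable parameters with a limit $\xi^*$ at $q^*$. The form $\mathcal B$ is analytic near $\xi^*$ and coercive modulo compact terms. The form $\mathcal B_0$ is a definable form in finitely many boundary means.

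Choose a closed subspace $\mathcal H_0$ of finite codimension on which $\mathcal B(\xi^*)$ is coercive and on which $\Pi$ and the means vanish. Minimization along $\mathcal H_0$ is analytic in $\xi$ near $\xi^*$. What remains is a finite-dimensional quadratic problem with definable coefficients, positive definite by i. Its minimum is definable by Cramer's rule.
\end{proof}

\subsection{Proof of Lemma \ref{l:KL}}
It suffices to consider one value of $\#q$ and one of the sets $O$, and then to add the resulting functions $\Psi$. Put $a:=\Pi\psi$, and let $f=\psi+g$ be the minimizer defining $\Phi(a,q)$. The function minimized equals
\[
Q(\psi)-2\int g\,(\Delta+\lambda)\psi+Q(g)+\Theta|\Pi g|^2.
\]
By Lemma \ref{l:def}.i. and the Euler--Lagrange equation,
\begin{equation}\label{e:red}
\|g\|_{H^1}+\|(\Delta+\lambda)g\|+|\nabla_a\Phi|\le C\eps,\qquad Q(\psi)-C\eps^2\le\Phi\le Q(\psi)\le2\eps.
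\end{equation}

Given velocities $\dot q_i$, choose a Lipschitz vector field $X$ on $S^2$ which vanishes on the disks $D_j$, with $X(q_i)=\dot q_i$ and
\[
\|X\|_\infty\le C|\dot q|,\qquad\|\nabla X\|_\infty\le C|\dot q|+C\max_{i\ne j}\frac{|\dot q_i-\dot q_j|}{|q_i-q_j|}.
\]
The derivative of $\Phi$ in the direction $\dot q$ is the inner variation
\[
\mathcal S(f,f):=\int(|\nabla f|^2-\lambda f^2)\dv X-2\langle\nabla_{\nabla f}X,\nabla f\rangle.
\]
Since $\psi$ vanishes near $q$, integration by parts gives, for $v=\psi+2g$,
\[
\mathcal S(\psi,v)=\int(X\cdot\nabla v)(\Delta+\lambda)\psi+(X\cdot\nabla\psi)(\Delta+\lambda)v.
\]
Writing $\mathcal S(f,f)=\mathcal S(\psi,v)+\mathcal S(g,g)$ and using \eqref{e:red}, we obtain
\begin{equation}\label{e:dq}
|\pa_q\Phi\cdot\dot q|\le C\eps\|X\|_\infty+C\eps^2\|\nabla X\|_\infty.
\end{equation}

Introduce the bounded coordinates $\vartheta_{ij}:=(q_i-q_j)|q_i-q_j|^{-2/3}$. As $|q_i-q_j|\ge\eps^3$, we have $|\dot q_i-\dot q_j|/|q_i-q_j|\le3|\dot\vartheta_{ij}|/\eps$. Regard $\Phi$ as a function on the bounded definable submanifold $\{(a,q,\vartheta(q)):|a|<C,\ q\in O\}$. By \eqref{e:red} and \eqref{e:dq}, its gradient at our point is at most $C\eps$.

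Kurdyka's theorem \cite[Theorem 1]{Ku} states that for a positive definable $C^1$ function $\Phi$ on a bounded open set there is an increasing definable $C^1$ function $\Psi_0$, with $\Psi_0(0^+)=0$, such that $\Psi_0'(\Phi)|\nabla\Phi|\ge1$ wherever $\Phi$ is small. By the monotonicity of definable functions near $0$, we may take $\Psi_0$ concave. We apply the theorem on $\{\Phi>0\}$, after extending $\Phi$ constantly along the normals to a definable tubular neighborhood of the submanifold.

If $Q(\psi)\ge2C\eps^2$, then $\Phi\ge Q(\psi)/2$, and so $C\eps\Psi_0'(Q(\psi)/2)\ge1$. Otherwise $\eps\,Q(\psi)^{-1/2}\ge c$. A multiple of $\Psi_0(x/2)+\sqrt x$ is the required function. \qed

\subsection{Proof of Proposition \ref{p:unique}}
Let $0\in\cN_U$ have frequency $\gamma$, and take $\lambda=\gamma(\gamma+1)$. Set
\[
\phi(s,\theta):=e^{\gamma s}h(e^{-s}\theta),\qquad\nu(s):=\cF(0,e^{-s})-\gamma,\qquad\nu_k:=\nu(k).
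\]
Then $\nu$ decreases to $0$. We may assume $\nu>0$, since otherwise $U$ is homogeneous near $0$. Away from the singular set,
\begin{equation}\label{e:cyl}
(\Delta+\lambda)\phi=(2\gamma+1)\phi_s-\phi_{ss}.
\end{equation}
We have $\int\phi\phi_s=-\nu\|\phi\|^2$, and the identities of Almgren and Pohozaev read, for almost every $s$,
\begin{equation}\label{e:alm}
\|\phi_s\|^2=(\nu^2-\nu'/2)\|\phi\|^2,\qquad Q(\phi)=\|\phi_s\|^2+(2\gamma+1)\nu\|\phi\|^2.
\end{equation}
For large $k$ put $\Delta_k:=\nu_{k-1}-\nu_{k+2}$ and $\eps:=\sqrt{\Delta_k}+\nu_{k-1}$. Constants below do not depend on $k$.

\medskip\noindent\textbf{Step 1: a good sphere.}
The derivative $\phi_s$ corresponds to the Jacobi field $\gamma h-x\cdot\nabla h$. By \eqref{e:alm}, its $L^2$ norm on $[k-1,k+2]\times S^2$ is at most $C\eps\|\phi(k)\|$. Subharmonicity then bounds $\phi_s$ pointwise in the interior, and Caccioppoli's inequality bounds $\phi_{ss}$ in $L^2$. By \eqref{e:cyl} and \eqref{e:alm}, we can choose $s\in[k,k+1]$ such that $V:=U_{0,e^{-s}}$ and $\psi:=h_V|_{S^2}/\|h_V\|$ satisfy
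\begin{equation}\label{e:good}
\|(\Delta+\lambda)\psi\|\le C\eps,\qquad Q(\psi)\ge\nu_{k+1},\qquad|x\cdot\nabla h_V-\gamma h_V|\le C\eps\ \text{ near }S^2.
\end{equation}

\medskip\noindent\textbf{Step 2: covering its singular points.}
In this step $H$ and $\cF$ refer to $V$. Let $p:=\cC_V\cap S^2$. For $y\in p$ and $r\le1/4$ we have $3/2\le\cF(y,r)\le\Lambda$ and $cr^{2\Lambda}\le H(y,r)\le Cr^3$. Given a large constant $b$, define $r(y)$ by
\[
H(y,r(y))=b^2\eps^2r(y)^2.
\]
Then $r(y)\ge c\eps^2$, and $r(y)\to0$ uniformly as $k\to\infty$. Moreover $H(y,r)\ge b^2\eps^2r^2$ for $r\ge r(y)$.

We claim that there are $b,\eta>0$ such that, for $y,y'\in p$,
\begin{equation}\label{e:drop}
r(y)\le r\le\eta,\quad r/2<|y-y'|\le r\quad\Longrightarrow\quad\cF(y,2r)-\cF(y,r)\ge\eta.
\end{equation}
Otherwise take counterexamples with $b\to\infty$, $\eta\to0$ and $y\to e\in S^2$. The rescalings $V_{y,r}$ converge along a subsequence to a state which is homogeneous in $B_2$. By the last estimate in \eqref{e:good}, the limit is invariant in the direction $e$. So it is a planar cone, singular only on $\R e$. But the points $(y'-y)/r$ converge to a nonzero singular point orthogonal to $e$. This proves the claim.

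By Vitali's lemma, choose $y_i\in p$ such that the balls $B_{r(y_i)}(y_i)$ are disjoint and the balls $B_{5r(y_i)}(y_i)$ cover $p$. By \eqref{e:drop} and the monotonicity of $\cF$, the distances from each $y_i$ to the other centers fall into at most $L$ dyadic intervals, with $L$ independent of $k$. A set with this property has at most $C^L$ points. Indeed, it can be split into $C$ subsets of diameter less than a quarter of its own, and each of them has the property with $L-1$. So the number of centers is bounded by some $M$.

Start with the radii $\rho_i=5r(y_i)$. Whenever two balls $B_{2\rho_i}(y_i)$ meet, discard the smaller one and multiply the radius of the larger one by $5$. After at most $M$ steps the balls $B_{2\rho_i}(y_i)$ are disjoint, the balls $B_{\rho_i}(y_i)$ cover $p$, and $r(y_i)\le\rho_i\le Cr(y_i)$. By doubling and the Lipschitz estimate,
\[
|V|\le C\eps\rho_i,\qquad|\nabla V|\le C\eps\qquad\text{in }B_{2\rho_i}(y_i).
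\]

\medskip\noindent\textbf{Step 3: the gradient inequality.}
Let $\chi$ be a standard cut-off which vanishes in the balls $B_{\rho_i}(y_i)$ and equals $1$ outside the doubled balls. Then $\chi\psi$ is a smooth section of $L_q$, where $q$ is the set of centers of the balls with nontrivial holonomy. These are at mutual distance at least $c\eps^2$. By Step 2 and \eqref{e:good},
\[
\|(\Delta+\lambda)(\chi\psi)\|\le C\eps,\qquad Q(\chi\psi)\ge\nu_{k+1}-C\eps^2.
\]
Either $\nu_{k+1}\le2C\eps^2$, or Lemma \ref{l:KL} applies, with $C\eps$ in place of $\eps$, and $Q(\chi\psi)\ge\nu_{k+1}/2$. In both cases $\eps\Psi_1'(\nu_{k+1})\ge c$, where $\Psi_1(x):=\Psi(x/2)+\sqrt x$. Now $\eps\le2\sqrt{\Delta_k}+\nu_{k+1}$, and $x\Psi_1'(x)\le\Psi_1(x)\to0$ as $x\to0$. So, for large $k$,
\[
\sqrt{\Delta_k}\,\Psi_1'(\nu_{k+1})\ge c.
\]

\medskip\noindent\textbf{Step 4: finite length.}
If $\nu_{k-1}\le2\nu_{k+1}$, concavity gives
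\[
\sqrt{\Delta_k}\le C\Psi_1'(\nu_{k-1}/2)\Delta_k\le C\big(\Psi_1(\nu_{k-1}/2)-\Psi_1(\nu_{k+2}/2)\big).
\]
Otherwise $\sqrt{\Delta_k}\le4(\sqrt{\nu_{k-1}}-\sqrt{\nu_{k+2}})$. Hence $\sum\sqrt{\Delta_k}<\infty$. By \eqref{e:alm}, the speed of the curve $s\mapsto U_{0,e^{-s}}$ in $L^2(S^2;\R^N)$ is a constant multiple of $\sqrt{-\nu'}$. So the curve has finite length and converges. All blow-ups have the same trace on $S^2$ and, being homogeneous, they coincide. \qed

\section{Cones of low index}\label{s:5}

\begin{proposition}\label{p:class}
A cone $\bC$ in $\R^3$ with $\ind\bC\le3$ is $\mathbf P$, $\mathbf Y$ or $\mathbf T$, up to a rotation, a positive factor and a relabeling.
\end{proposition}

Blow-ups of $\bC$ at points of $S^2$ are planar, so $\bC$ has finitely many singular points on $S^2$. Those with holonomy $-1$ form the set $q$ of \emph{branch points}. In a local complex coordinate, every eigensection has the form $\operatorname{Re}(az^{k/2})+o(|z|^{k/2})$ with $a\ne0$, where $k$ is odd exactly at the branch points. Its nodal set there consists of $k$ arcs meeting at equal angles. (At a branch point, lift by $z=\zeta^2$.) For $p\in q$, we write $a_p(f)$ for the coefficient of $z^{1/2}$ in $f$.

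\begin{proof}
\textbf{Step 1: there are four branch points.}
Let $k_p\ge3$ be the number of nodal arcs of $h$ at a singular point $p$. By Euler's formula there are at least $2+\frac12\sum(k_p-2)$ nodal domains. So \eqref{e:courant} gives
\begin{equation}\label{e:euler}
\sum_p(k_p-2)\le4.
\end{equation}
If $q=\emptyset$, then $h$ is a harmonic polynomial, the index is $\gamma^2$, and $\bC$ is $\mathbf P$. If $q\ne\emptyset$ and $\bC$ is invariant in some direction, then \eqref{e:euler} shows that $\bC$ is $\mathbf Y$.

In the remaining case, the fields $\pa_eh$ form a three-dimensional space $W$ of eigensections of degree $\mu:=\gamma-1>0$. As the index is at most $3$, $W$ is the space of all ground states. Suppose that $q=\{p,p'\}$. Choose $f\in W\setminus\{0\}$ with $a_p(f)=0$. Its nodal graph has at most one vertex of degree one, so it contains a cycle. This is impossible for a ground state. By \eqref{e:euler}, $q$ has four points, all with $k_p=3$, and there are no other singular points. In particular,
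\begin{equation}\label{e:ap}
a_p(\pa_eh)=0\quad\Longleftrightarrow\quad e\in\R p.
\end{equation}

\medskip\noindent\textbf{Step 2: a M\"obius map preserving $q$ is an isometry.}
In suitable coordinates the Jacobian of the map is $\ell^{-2}$, where
\[
\ell:=c|x|-sx_3,\qquad c=\cosh t,\quad s=\sinh t,\quad t\ge0.
\]
We must show that $t=0$. Integrals in this step are over $S^2$. The map preserves $L_q$ and the Dirichlet integral. So every section satisfies $\int|\nabla_{S^2}f|^2\ge\mu(\mu+1)\int f^2\ell^{-2}$.

Let $w:=\nabla h$ and $F:=|w|^2$. Apply this inequality to $f=\ell^{-\mu}w_j$ and sum over $j$. The eigenvalue equation for $w_j$ and the identity $|\nabla_{S^2}\ell|^2=2c\ell-1-\ell^2$ give
\begin{equation}\label{e:pos}
\int F\big(\ell^{-2\mu}+2\mu c\,\ell^{-2\mu-1}-(2\mu+1)\ell^{-2\mu-2}\big)\ge0.
\end{equation}

We integrate by parts using the fact that the divergence of a vector field homogeneous of degree $-2$ has zero integral over $S^2$. On $S^2$ we have
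\[
s\,\pa_3\ell=1-c\ell,\qquad\pa_t\ell=-\pa_3\ell,\qquad|\nabla\ell|^2=2c\ell-1,\qquad\Delta\ell=2c.
\]
Define
\[
E(t):=\int\ell^{-2\mu-1}\pa_3F,\quad E_1(t):=\int\ell^{-2\mu-2}\pa_3F,\quad G(t):=\int\ell^{-2\mu-1}|\pa_3w|^2.
\]
Since $E=-\int F\,\pa_3(\ell^{-2\mu-1}|x|^{-1})$, the left side of \eqref{e:pos} equals $-sE$. Differentiation in $t$ gives
\begin{equation}\label{e:E1}
sE'=(2\mu+1)(E_1-cE).
\end{equation}

The tensor $2w_iw_j-\delta_{ij}F$ is divergence free in distributions, and hence so is its Laplacian. Since $\cC_\bC$ has zero capacity and $\nabla w$ is symmetric, $\Delta(w_iw_j)=2\pa_iw\cdot\pa_jw$ in distributions. So the vector field with components $2\pa_3w\cdot\pa_jw-\delta_{3j}|\nabla w|^2$ is divergence free. Multiplying it by $\ell^{-2\mu}$ and using $x\cdot\nabla w=\mu w$, we get
\begin{align*}
\mu cE-2sG&=\int\ell^{-2\mu-1}\pa_3\ell\,|\nabla w|^2=-\frac1{4\mu}\int\pa_3(\ell^{-2\mu})\,\Delta F\\
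&=\frac1{4\mu}\int\Delta(\ell^{-2\mu})\,\pa_3F=2\mu cE-\frac{2\mu+1}2E_1.
\end{align*}
Together with \eqref{e:E1}, this gives, for every value of the parameter $t$,
\[
(sE)'=4sG.
\]
Here $G>0$, because $\pa_3h$ is a nonzero homogeneous section of positive degree. So $sE>0$ for $t>0$, and \eqref{e:pos} forces $t=0$.

\medskip\noindent\textbf{Step 3: symmetry.}
Any four points are permuted transitively by a Klein four-group of M\"obius maps. By Step 2, we may assume that it is the group $\mathcal V$ formed by the identity and the half-turns $R_j$ about the coordinate axes. Thus $q$ is the orbit of a point $p=(p_1,p_2,p_3)$ lying on none of the axes.

We claim that every isometry $R$ preserving $q$ preserves $|h|$. The section $h':=h\circ R$ has its derivatives in $W$, and $a_p(\pa_ph')=0$. By \eqref{e:ap}, $\pa_p(h'-\kappa h)=0$ for some $\kappa\in\R$. Take $p'\in q\setminus\{\pm p\}$. The section $h'-\kappa h$ vanishes on the ray through $p'$, and hence on the half-plane $\R_+p'+\R p$. So it has two opposite nodal arcs at $p'$. This is impossible for a nonzero eigensection, which has an odd number of arcs at equal angles. Thus $h'=\kappa h$, and $|\kappa|=1$.

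\medskip\noindent\textbf{Step 4: $q$ is a regular tetrahedron.}
The quotient $X:=S^2/\mathcal V$ is a topological sphere with cone points $\bar e_1,\bar e_2,\bar e_3$ and a marked point $\bar p$. By Step 3, each $w_i$ descends to an eigensection on $X$. Its branch points are $\bar p$ and those $\bar e_j$ at which $w_i$ is odd under $R_j$. The three branch sets are different, since $w_i$ and $w_l$ have opposite parity at $e_i$ when $l\ne i$. We use two observations.
\begin{itemize}
\item[(a)] Two eigensections on $X$ whose moduli agree on an open set have the same branch points. Indeed, their squares are analytic outside a finite set and so agree everywhere, and the branch points are the odd vertices of the nodal graph.
\item[(b)] Let $g\ge0$ be a continuous $H^1$ function on $X$ with Rayleigh quotient $\mu(\mu+1)$, vanishing on an arc from $\bar p$ to $\bar e_j$. Then $g$ is the modulus of an eigensection with branch set $\{\bar p,\bar e_j\}$. Indeed, changing sign across the arc defines a section with this branch set, and its lift to $S^2$ is a ground state of $L_q$.
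\end{itemize}

The nodal graph of $w_i$ contains an arc from $\bar p$ to another odd vertex $\bar e_j$. By (a) and (b), the branch set of $w_i$ is $\{\bar p,\bar e_j\}$. As the three branch sets differ, each $j$ occurs. We denote the corresponding eigensection by $f_j$.

Suppose that $|p_1|>|p_2|$. The reflection $R$ exchanging $x_1$ and $x_2$ acts on $X$. It exchanges the halves $X_1=\{|x_1|\ge|x_2|\}$ and $X_2=\{|x_2|\ge|x_1|\}$, and fixes their common boundary pointwise. Define
\[
g:=\min\{|f_2|,|f_2|\circ R\}\ \text{ on }X_1,\qquad g:=\max\{|f_2|,|f_2|\circ R\}\ \text{ on }X_2.
\]
Then $g$ has the same Rayleigh quotient as $f_2$. Folding the nodal arc of $f_2$ into $X_1$ gives a path from $\bar p$ to $\bar e_1$ on which $g=0$. By (b), $g$ is the modulus of an eigensection with branch set $\{\bar p,\bar e_1\}$. But $g$ agrees on an open set with $|f_2|$ or with $|f_2|\circ R$, whose branch sets are $\{\bar p,\bar e_2\}$ and $\{R\bar p,\bar e_1\}$. Since $R\bar p\ne\bar p$, this contradicts (a). The same argument applies to every pair of indices, so $|p_1|=|p_2|=|p_3|$.

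\medskip\noindent\textbf{Step 5: conclusion.}
By Step 3, $|h|$ has all the symmetries of the regular tetrahedron $q$. A reflection fixing two vertices preserves one of the three nodal arcs at each of them. So the nodal set contains the short or the long great circle arc between these vertices, and by symmetry the same alternative holds for all pairs. The long arcs cross at $-p$, which is not a singular point. Hence the nodal set contains the six edges. There are at most four nodal domains, so they are the four faces. Adjacent domains carry different species, by (A), and $\bC$ is $\mathbf T$.
\end{proof}

\section{Generic segregated states}\label{s:6}

\subsection{Proof of Theorem \ref{t:index}}
Fix $I$. The cones of index at least $I$ form a separable subset of $C(\overline{B_2};\R^N)$. So they are covered by countably many open balls, with centers $\bC_i$ in this set and radii $\delta(\bC_i)$ given by Proposition \ref{p:sard}. Apply that proposition to all the $\bC_i$, to an exhaustion of $\Omega$ by compact sets $K$, and to all admissible rational $r_0$. Then intersect the resulting residual sets, also over $I$. A point with a unique blow-up of index at least $I$ belongs to one of the countably many corresponding sets $Z_U$. This proves the first assertion.

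By Lemma \ref{l:hidden} and \eqref{e:courant}, a blow-up at a point of multiplicity $k$ has index at least $k-1$. This gives i.

For ii., let $\bC$ be a cone in $\R^n$ of index at most $3$. Its derivatives $\pa_eh$ span a space of dimension at most $3$, so $\bC$ is the trivial extension of a cone in $\R^3$. The Jacobi fields of that cone extend trivially, so its index is at most $3$ as well. By Proposition \ref{p:class}, $\bC$ is one of the three models. Hence the remaining points of $\cN_U^*$ have index at least $4$. \qed

\subsection{Proof of Theorem \ref{t:main}}
Let $\cU_K$ be the set of the maps $U\in\cU_N(\Omega)\setminus\{0\}$ all of whose nodal points in $K$ are Plateau points.

\medskip\noindent\textbf{Density.}
By Proposition \ref{p:unique}, $\cN_U^*=\cN_U$ for every $U\ne0$. By Theorem \ref{t:index}, for $U$ in a residual set all blow-ups have index at most $3$. By Proposition \ref{p:class}, this residual set is contained in $\cU_K$, which is therefore dense.

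\medskip\noindent\textbf{Openness.}
Let $U^j\to U\in\cU_K$, and let $x_j\in\cN_{U^j}\cap K$ converge to $x$. Then $x$ is a Plateau point of $U$. It suffices to show that $x_j$ is a Plateau point of $U^j$ for large $j$.

If the blow-up at $x$ is $\mathbf P$ or $\mathbf Y$, then $\gamma_{U^j}(x_j)<3/2+\delta_3$ for large $j$, and (C) applies. If it is $\mathbf T$, fix a small $r$ such that (D) applies to $U^j_{x,r}$ for all large $j$. At the point corresponding to $\Xi(0)$ the blow-up is $\mathbf T$. At the other nearby nodal points the vanishing order is $1$ or $3/2$, because $\Xi$ is bi-Lipschitz, and (C) applies again.

\medskip
Intersecting the sets $\cU_K$ over an exhaustion of $\Omega$ gives a residual set on which every nodal point is a Plateau point. Statements i. and ii. follow from Lemma \ref{l:hidden}, (C) and (D). \qed

\end{document}
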